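# The Lê numbers of the square and the Milnor radius of a μ-constant family

Claude

*Autonomous unpublished manuscript*

## Introduction

A Milnor radius for an isolated hypersurface singularity is a number $r>0$ such that, in the ball of radius $r$, the hypersurface is smooth off the origin and transverse to every sphere centred at the origin. Inside such a ball the hypersurface is a cone [11, Theorem 2.10]. Each member of a family has its own Milnor radius, and one would like a single radius to serve for all members near a given one. In this note we show that constancy of the Milnor number does not provide such a *uniform Milnor radius*, whatever coordinates are used, and we count the obstructions.

The problem appears in the work of Lê and Ramanujam [8]. Having no uniform radius, they compared a small ball for $f_t$ with a larger ball for $f_0$ by means of the $h$-cobordism theorem, which excludes surfaces. Oka [12] and O'Shea [14] showed that a uniform radius makes this detour unnecessary. Following O'Shea, we say that a family has *vanishing folds* if there are tangencies between $V(f_t)$ and spheres which tend to the origin with $t$. Whitney equisingular families have none, and neither do weighted homogeneous families in their given coordinates.

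Whether a $\mu$-constant family can have vanishing folds has remained open. Fernández de Bobadilla and Pełka record the question in [5, §1.1] as the main obstacle to comparing the symplectic Milnor fibres of such a family. Their proof of equimultiplicity is designed to go around it. Topological triviality in the surface case has recently been announced in [13].

The closest earlier result we know is a theorem of Trotman [16]: if Whitney's condition (b) fails, then tangencies occur for a suitably chosen $C^1$ tubular neighbourhood. It does not give holomorphic coordinates with this property, nor a family for which all choices are bad. The limiting angles between secants and tangent planes in the examples of Briançon and Speder were studied by Bekka and Trotman [2].

Our starting point is an idea of Fernández de Bobadilla and Gaffney [4]. Replacing $f$ by $f^2$ leaves the hypersurface unchanged, but turns its conormal variety into a component of the exceptional divisor of the Jacobian blowup. The Lê numbers of $f^2$ therefore detect limits of tangent hyperplanes which the Milnor number misses. We apply this to a $\mu$-constant family in $\mathbf C^n$ and find that *the jump of the $i$-th Lê number of $f_t^2$ is exactly the number of vanishing folds of Morse index $n-1-i$*, for sufficiently eccentric ellipsoids in general position. Consequently, a family has a uniform Milnor radius in all linear coordinates if and only if it is Whitney equisingular.

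This leaves the possibility that well chosen coordinates always remove the folds. They do not: *for every $n\ge3$ there is a $\mu$-constant family in $\mathbf C^n$ with no uniform Milnor radius in any holomorphic coordinates, even coordinates depending on $t$*. The simplest member of our series is
$$(z^3-y^4)^2+xy^5z^2+x^{24}+y^7z-ty^8 .$$
For small $t>0$ this surface contains a loop of size $t^3$ which does not bound in the ball of radius $t^2/100$.

In the first section we locate the jumps of the Lê numbers of the square on the space of limits of secants and tangent hyperplanes. In the second we derive the formula for the folds. The third contains the counterexample, and the fourth some examples and a question.

## 1. The Lê numbers of the square in a family

Setup: Let $f:(\mathbf C^n\times\mathbf C,0)\to(\mathbf C,0)$, $n\ge2$, be holomorphic, with $f_t(0)=0$ and $\mu(f_t)$ finite and constant. Choose a ball $B$ and a disc $D$ such that, for $t\in D$, the function $f_t$ has no critical point in $B\setminus\{0\}$. Put $X=V(f)$ and $X_t=V(f_t)$, and call $\{0\}\times D$ the axis.

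Let $\mu^j$ be the Milnor number of a general $j$-dimensional linear section, with $\mu^0=1$. Let $\lambda^i$ be the generic Lê numbers of Massey [10]. By [4, Lemma 1.2],
$$\lambda^0(f_t^2)=2\mu^n+\mu^{n-1},\qquad \lambda^i(f_t^2)=\mu^{n-i}+\mu^{n-i-1}\quad(1\le i\le n-1).\tag{1.1}$$
In general linear coordinates, Teissier's formula [15] gives, for $0\le i\le n-1$,
$$\dim_{\mathbf C}\mathcal O_n\Big/\Big(x_1,\dots,x_i,f_t,\frac{\partial f_t}{\partial x_{i+2}},\dots,\frac{\partial f_t}{\partial x_n}\Big)=\mu^{n-i}+\mu^{n-i-1}.\tag{1.2}$$
By semicontinuity, one general choice of coordinates serves for $t=0$ and for all small $t\neq0$. We write
$$\delta_i=\lambda^i(f_0^2)-\lambda^i(f_t^2),\qquad 0<|t|\ll1 .$$

The component which squaring adds to the exceptional divisor is the relative conormal variety of $X$. We blow it up along the axis, as in the work of Lê and Teissier [9]. Explicitly, let $\mathbf P$ and $\check{\mathbf P}$ be the spaces of lines and of hyperplanes in $\mathbf C^n$. Let $N$ be the normalization of the closure in $B\times D\times\mathbf P\times\check{\mathbf P}$ of
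$$\{(p,t,[p],[d_pf_t]) : p\in X_t\setminus\{0\}\}.$$
It has pure dimension $n$ and is proper over $B\times D$. Denote its projection to $\mathbf P\times\check{\mathbf P}$ by $\pi$, and its compact fibre over $(0,0)$ by $N^0$.

The preimage $E$ of the axis has pure dimension $n-1$, and $N\setminus E$ is identified with $X$ minus the axis. After shrinking $D$, each component of $E$ is either *horizontal*, meaning that it maps onto $D$, or *vertical*, meaning that it lies in $N^0$. The map $\pi$ is finite on $N^0$.

Near a general point of a component of $E$, the space $N$ is smooth and $E$ is given by a coordinate $s=0$. There we can write
$$p=s^kv,\qquad \pi=([v],[\xi]),$$
where $k\ge1$, and the vector $v$ and covector $\xi$ are holomorphic and nowhere zero. Since $\ker\xi$ is tangent to $X_t$, the form $\xi\cdot dp$ vanishes on vectors killed by $dt$.

Let $I\subset\mathbf P\times\check{\mathbf P}$ be the incidence variety $\xi\cdot v=0$. The next lemma is a version of the contact argument of [9].

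**Lemma (1.1)** *Every horizontal component of $E$ is mapped into $I$ by $\pi$. No vertical component is.*

**Proof.** At a general point of a horizontal component, both $s$ and $t$ can be taken among the coordinates. Evaluating $\xi\cdot dp$ on $\partial/\partial s$ gives $\xi\cdot(kv+s\,\partial v/\partial s)=0$. Hence $\xi\cdot v=0$ when $s=0$.

At a general point of a vertical component $W$, choose coordinates $(s,\zeta_1,\dots,\zeta_{n-1})$ with $t=s^e$. Evaluating on $\partial/\partial\zeta_j$ gives
$$\xi\cdot\frac{\partial v}{\partial\zeta_j}=0\qquad(1\le j\le n-1).\tag{1.3}$$
If $\pi(W)$ were contained in $I$, it would be an integral variety of the contact form $\xi\cdot dv$ on $I=\mathbf P(T^*\mathbf P)$. As $\dim I=2n-3$, such a variety has dimension at most $n-2$. But $\pi(W)$ has dimension $n-1$. ∎

Call $q\in N^0$ *good* if $\pi(q)\notin I$ and $N$ has coordinates $(s,\zeta)$ centred at $q$ in which $t=s^e$ and $p=s^kv$ as above. Write $e(q)$ for the exponent $e$. By the lemma, the points of $N^0$ which are not good lie in an analytic subset of dimension at most $n-2$.

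A linear coordinate system determines the $(n-1)$-dimensional varieties
$$S_i=\{v_1=\dots=v_i=0,\ \ \xi_{i+2}=\dots=\xi_n=0\}\subset\mathbf P\times\check{\mathbf P},\qquad 0\le i\le n-1 .$$
On $S_i$ we have $\xi\cdot v=\xi_{i+1}v_{i+1}$. Hence $S_i\cap I$ has dimension $n-2$, and different $S_i$ meet only inside $I$.

**Lemma (1.2)** *In general linear coordinates, the set $Q_i=N^0\cap\pi^{-1}(S_i)$ is finite and consists of good points, at which $\pi|_{N^0}$ is transverse to $S_i$. Moreover,*
$$\sum_{q\in Q_i}e(q)=\delta_i .$$

**Proof.** The group $GL_n$ has two orbits on $\mathbf P\times\check{\mathbf P}$, namely $I$ and its complement. We apply Kleiman's transversality theorem [6] to each.

In $I$, both $S_i\cap I$ and $\pi(N^0)\cap I$ have dimension at most $n-2$. Since $2n-4<\dim I$, a general translate of the first misses the second. In the complement of $I$, a general translate of $S_i$ misses the image of the points which are not good, and is transverse to $\pi|_{N^0}$ at the others. Finiteness follows from compactness.

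Now consider
$$C=V\Big(x_1,\dots,x_i,f,\frac{\partial f}{\partial x_{i+2}},\dots,\frac{\partial f}{\partial x_n}\Big)\subset B\times D .$$
By (1.2), its germ at the origin is a complete intersection curve, finite and flat over $D$. By conservation of number, the part of a nearby fibre of $C$ lying off the axis has length equal to the jump of $\mu^{n-i}+\mu^{n-i-1}$. This jump is $\delta_i$, by (1.1) and the constancy of $\mu^n$.

Off the axis, $C$ is the scheme $\pi^{-1}(S_i)$. Near $q\in Q_i$, transversality makes $\pi^{-1}(S_i)$ a smooth disc with coordinate $s$. It contributes $e(q)$ reduced points to each nearby fibre $t\ne0$. By properness there are no other contributions. ∎

## 2. The formula for the vanishing folds

Let $h$ be a Hermitian inner product on $\mathbf C^n$, linear in the first variable. A point $p\in X_t\setminus\{0\}$ is critical for the function $h(p,p)$ on $X_t$ exactly when $T_pX_t=p^\perp$. Equivalently, the corresponding point of $N$ is mapped by $\pi$ into
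$$\Delta_h=\{([v],[h(\cdot,v)]) : v\ne0\}.$$
This is a compact set disjoint from $I$.

The idea is to let $\Delta_h$ degenerate to $\bigcup_i S_i$. The resulting count is related to the cell decompositions by successive hyperplane sections of Lê [7] and Massey [10].

**Theorem (2.1)** *Take general linear coordinates, and put $\rho_\varepsilon=\sum_j\varepsilon^j|x_j|^2$. There is a ball $B'$ about the origin such that, for all small $\varepsilon>0$ and all small $t\neq0$, the restriction of $\rho_\varepsilon$ to $(X_t\cap B')\setminus\{0\}$ is a Morse function with exactly*
$$\lambda^i(f_0^2)-\lambda^i(f_t^2)$$
*critical points of index $n-1-i$, for $0\le i\le n-1$, and no others. These points tend to the origin with $t$.*

**Proof.** Write $\Delta_\varepsilon$ for the set $\Delta_h$ belonging to $\rho_\varepsilon$. On it, $\xi_j$ is proportional to $\varepsilon^j\bar v_j$. Where $v_{i+1}\xi_{i+1}\neq0$, its equations can be written as
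$$\frac{v_j}{v_{i+1}}=\varepsilon^{\,i+1-j}\,\overline{\Big(\frac{\xi_j}{\xi_{i+1}}\Big)}\quad(j\le i),\qquad 
\frac{\xi_j}{\xi_{i+1}}=\varepsilon^{\,j-i-1}\,\overline{\Big(\frac{v_j}{v_{i+1}}\Big)}\quad(j\ge i+2).\tag{2.1}$$
Suppose $([v],[\xi])$ is a limit of points of $\Delta_\varepsilon$ as $\varepsilon\to0$, and let $v_{i+1}$ be the first nonzero coordinate of $v$. The second group of equations shows that the limit lies in $S_i$. By properness, when $p$, $t$ and $\varepsilon$ are small, every critical point therefore lies in a prescribed neighbourhood of $\bigcup_iQ_i$.

Fix $q\in Q_i$, with its coordinates $(s,\zeta)$. Since $q$ is good, $v_{i+1}\xi_{i+1}\ne0$ near $q$. The equations (2.1) are smooth in $\varepsilon$, and for $\varepsilon=0$ they define $S_i$. By Lemma 1.2 and the implicit function theorem, they have a unique small solution $\zeta$ for each small $(s,\varepsilon)$. As $t=s^{e(q)}$, this gives $e(q)$ critical points for each small $t\neq0$. They tend to the origin because $p=s^kv$. Thus $Q_i$ accounts for exactly $\delta_i$ critical points.

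It remains to compute their index. Rescale $\xi$ near $q$ so that $\xi\cdot v=1$. Fix one of the critical points, and replace $\rho_\varepsilon$ by the proportional form
$$h=c\sum_j\varepsilon^{\,j-i-1}|x_j|^2,$$
with $c>0$ chosen so that $h(v,v)=1$ at that point. Then $\xi=h(\cdot,v)$ there. By the first group of equations in (2.1), $c$ tends to $|v_{i+1}(q)|^{-2}$ as $(s,\varepsilon)\to0$.

With $s\ne0$ fixed, $\zeta$ is a coordinate system on $X_t$. Denote the derivatives of $v$ and $\xi$ in a direction of the $\zeta$-space by $\dot v$ and $\dot\xi$. Then $\dot v$ ranges over $H=\ker\xi=v^\perp$. Differentiating $\xi\cdot v=1$ and using (1.3) gives $\dot\xi\cdot v=0$. Differentiating (1.3) shows that $\dot\xi$, paired with vectors of $H$, defines a symmetric bilinear form on $H$. It also shows that the quadratic term in the Taylor expansion of $h(v,v)$ is
$$|\dot v|_h^2-\operatorname{Re}(\dot\xi\cdot\dot v).$$

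By Takagi's factorization, there are $h$-orthonormal coordinates $\eta_l$ on $H$ in which $\dot\xi\cdot\dot v=\sum_l\sigma_l\eta_l^2$, with $\sigma_l\ge0$. The real quadratic form above then has eigenvalues $1\pm\sigma_l$. On the other hand, using the dual norm on covectors,
$$G:=|\dot\xi|_h^2-|\dot v|_h^2=\sum_l(\sigma_l^2-1)|\eta_l|^2 .$$
So the critical point is nondegenerate if the Hermitian form $G$ is nondegenerate. Its Morse index is then the number of positive eigenvalues of $G$.

In the original coordinates,
$$G=\sum_j\Big(c^{-1}\varepsilon^{\,i+1-j}|\dot\xi_j|^2-c\,\varepsilon^{\,j-i-1}|\dot v_j|^2\Big).$$
Transversality to $S_i$ says that $\dot v_1,\dots,\dot v_i,\dot\xi_{i+2},\dots,\dot\xi_n$ form a basis of linear forms on the $\zeta$-space at $q$. They remain a basis, with uniform bounds, near $q$.

On the $(n-1-i)$-dimensional subspace $\dot v_1=\dots=\dot v_i=0$, we have
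$$G\ \ge\ \frac1{c\varepsilon}\sum_{j\ge i+2}|\dot\xi_j|^2-c\sum_{j\ge i+1}|\dot v_j|^2,$$
which is positive definite for small $\varepsilon$. On the $i$-dimensional subspace $\dot\xi_{i+2}=\dots=\dot\xi_n=0$, we have
$$G\ \le\ \frac1c\sum_{j\le i+1}|\dot\xi_j|^2-\frac c\varepsilon\sum_{j\le i}|\dot v_j|^2,$$
which is negative definite for small $\varepsilon$. Hence $G$ is nondegenerate and the index is $n-1-i$. ∎

**Corollary (2.2)** *For a $\mu$-constant family, the following are equivalent:*

1. *there is a uniform Milnor radius in every linear coordinate system;*
2. *the Lê numbers of $f_t^2$ are constant;*
3. *the family is Whitney equisingular.*

**Proof.** The equivalence of (2) and (3) is [4, Corollary 1.3]. If (2) fails, Theorem 2.1 gives vanishing folds in the coordinates $\varepsilon^{j/2}x_j$, so (1) fails.

Suppose (2) holds. The classes of the $S_i$ are the monomials of degree $n-1$ in the two hyperplane classes of $\mathbf P\times\check{\mathbf P}$, and the sum of those two classes is ample. Hence every $(n-1)$-dimensional subvariety meets some $S_i$. All the sets $Q_i$ are empty by Lemma 1.2, so $E$ has no vertical component. Lemma 1.1 now gives $\pi(N^0)\subset I$. For any $h$, properness provides a neighbourhood of $(0,0)$ over which $\pi$ avoids $\Delta_h$. This proves (1). ∎

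Notice that (1.1) gives
$$\sum_i(-1)^i\lambda^i(f_t^2)=2\mu(f_t)+(-1)^{n-1}.$$
Thus constancy of $\mu$ forces only the signed number of folds to vanish.

## 3. A family with vanishing folds in all coordinates

A fold of index one and a fold of index two may cancel when the metric changes. To prevent this, we make them occur at distances of different orders in $t$. We start from a weighted homogeneous family whose section $x=0$ degenerates, which is the mechanism of Briançon and Speder [3]. We then add one term of higher weight.

Fix $n\ge3$ and $a\ge3$, and put $d=2a(a+1)$. In the variables $x,y,z,x_4,\dots,x_n$, define
$$f_t=(z^a-y^{a+1})^2+xy^{a+2}z^{a-1}+x^d+\sum_{j\ge4}x_j^d+y^{2a+1}z-ty^{2a+2}.\tag{3.1}$$

**Lemma (3.1)** *For all small $t$, we have $\mu(f_t)=(4a^2-1)(d-1)^{n-2}$.*

**Proof.** Give $y$ weight $a$, $z$ weight $a+1$, and the other variables weight $1$. The monomial $y^{2a+1}z$ has weight $d+1$, and all other terms have weight $d$. A semi-weighted homogeneous function has the Milnor number of its initial part, which is determined by the weights [1, §12]. Having an isolated singularity is an open condition on the initial part. It therefore suffices to prove that
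$$g^2+m+x^d,\qquad\text{where } g=z^a-y^{a+1},\quad m=xy^{a+2}z^{a-1},$$
has no critical point in $\mathbf C^3$ other than the origin.

At a critical point with $x=0$, the $x$-derivative gives $yz=0$. The other two derivatives then give $y=z=0$.

At a critical point with $x\ne0$, the $x$-derivative gives $m\ne0$. The three equations become
$$x^d=-\frac md,\qquad gy^{a+1}=\frac{a+2}{2a+2}\,m,\qquad gz^a=-\frac{a-1}{2a}\,m .$$
Subtracting the second from the third gives $g^2=-m(d-1)/d$. Both $|y|^{a+1}$ and $|z|^a$ are less than $|m/g|$. Hence
$$|m|^d=|x|^d\,\big(|y|^{a+1}\big)^{2a(a+2)}\big(|z|^a\big)^{2(a^2-1)}
<\frac{|m|}d\Big|\frac mg\Big|^{2d-2}
=\frac1d\Big(\frac d{d-1}\Big)^{d-1}|m|^d .$$
The coefficient on the right is less than $3/d<1$, a contradiction. ∎

Write $B_r$ for the closed Euclidean ball of radius $r$.

**Theorem (3.2)** *For the family* (3.1) *and real $t$ with $0<t<1/200$, there is a loop in $X_t\cap B_{2t^a}$ whose class in $H_1(X_t\cap B_{t^2/100};\mathbf Z)$ has infinite order.*

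**Proof.** On the open set $yz\ne0$, replace $y,z$ by the coordinates
$$u=\frac zy,\qquad w=\frac{z^a}{y^{a+1}}-1 .$$
They range over $u\ne0$, $w\ne-1$, and the inverse substitution is
$$y=\frac{u^a}{1+w},\qquad z=\frac{u^{a+1}}{1+w}.$$
Dividing $f_t$ by $y^{2a+2}$, we find that the equation of $X_t$ is
$$w^2-t+u+\frac{x(1+w)}u+\frac{(1+w)^{2a+2}}{u^d}\Big(x^d+\sum_{j\ge4}x_j^d\Big)=0.\tag{3.2}$$

Set $x=x_4=\dots=x_n=0$ and $u=t-w^2$. This gives the path
$$\gamma_t(w)=\Big(0,\ \frac{(t-w^2)^a}{1+w},\ \frac{(t-w^2)^{a+1}}{1+w},\ 0,\dots,0\Big),\qquad -\sqrt t\le w\le\sqrt t ,$$
in $X_t$. Both endpoints are the origin, so $\gamma_t$ is a loop. Its norm is at most $t^a\sqrt{1+t^2}/(1-\sqrt t)<2t^a$.

Put $R=t^2/100$ and $Y=X_t\cap B_R$. We construct a map from $Y$ to the circle which detects $\gamma_t$. Consider the subset
$$A=\{\,t/4\le|u|\le t/2,\quad |w|\le1/2,\quad \operatorname{Re}w\ge0\,\}$$
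of $\mathbf C^n$. The formulas for $y$ and $z$ show that it is closed in $\mathbf C^n$.

At a point of $A\cap Y$, we have $R/|u|\le t/25$ and $|1+w|\le3/2$. The fourth term of (3.2) therefore has modulus at most $3t/50$. Since $2a+2\le d$ and $|x|^d+\sum_j|x_j|^d\le R^d$, the last term has modulus at most $(3t/50)^d\le 3t/50$. Thus
$$|w^2-t|\le \frac t2+\frac{6t}{50}<t .$$
It follows that $\operatorname{Re}w\neq0$ and $|w|<\sqrt{2t}<1/2$. So $Y$ meets the frontier of $A$ only where $|u|=t/4$ or $|u|=t/2$.

Consequently the map $\varphi:Y\to\mathbf R/\mathbf Z$ defined by
$$\varphi=\frac{4|u|}t-1\ \text{ on }A\cap Y,\qquad \varphi=0\ \text{ elsewhere},$$
is continuous. The loop $\gamma_t$ lies in $A$ exactly for $\sqrt{t/2}\le w\le\sqrt{3t/4}$. On this interval $u$ decreases from $t/2$ to $t/4$. Hence $\varphi\circ\gamma_t$ has degree $-1$. ∎

**Corollary (3.3)** *For every $n\ge3$, the $\mu$-constant family* (3.1) *has no uniform Milnor radius in any holomorphic coordinate system centred at the origin, even one depending holomorphically on $t$.*

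*More generally, let $\rho_t$ be any functions satisfying $K^{-1}|p|\le\rho_t(p)\le K|p|$ on a fixed neighbourhood of the origin, with $K$ independent of $t$. Then $X_t\cap\{\rho_t\le2Kt^a\}$ is not contractible for all small real $t>0$.*

**Proof.** This set contains $\gamma_t$ and is contained in $B_{2K^2t^a}$. Since $a\ge3$, that ball lies in $B_{t^2/100}$ for small $t$. Theorem 3.2 gives the second assertion.

The norm in any holomorphic family of coordinates satisfies the stated inequalities. If there were a uniform Milnor radius in those coordinates, the same set would be a cone for small $t$, and hence contractible. ∎

## 4. Examples

The first three examples show that a $\mu$-constant family may have a uniform radius in all linear coordinates, in only some, or in none.

**Example (4.1)** A $\mu$-constant family of plane curves has constant multiplicity. By (1.1), the Lê numbers of its square are constant, and Corollary 2.2 applies. Thus the bound $n\ge3$ in Corollary 3.3 is sharp.

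**Example (4.2)** Consider the family of Briançon and Speder [3],
$$z^5+tzy^6+y^7x+x^{15}.$$
The Euler vector $(x,2y,3z)$ is tangent to $X_t$ and has positive inner product with $(x,y,z)$. So there are no folds in these coordinates.

The Milnor number of a general plane section drops from $28$ to $26$, while the multiplicity is constant. Hence $(\delta_0,\delta_1,\delta_2)=(2,2,0)$. By Theorem 2.1, after a suitable linear change of coordinates the family has exactly four vanishing folds, two of index one and two of index two.

**Example (4.3)** Taking $n=a=3$ in (3.1) gives the family displayed in the introduction, with $\mu=805$ and multiplicity $6$. For $t=0$, a general plane section is a branch with semigroup $\langle6,8,25\rangle$ and Milnor number $36$. For small $t\ne0$, it is semi-weighted homogeneous with Milnor number $35$.

The ellipsoids of Theorem 2.1 therefore have just two vanishing folds. The one of index one creates the class of $\gamma_t$, and the one of index two kills it. No change of coordinates removes the folds. If the term $y^7z$ is deleted, the family becomes weighted homogeneous and has a uniform radius in the given coordinates.

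**Example (4.4)** The exponent $a$ also restricts the trivializations of (3.1). Suppose $\Phi_t$ are homeomorphisms between neighbourhoods of the origin in $X_0$ and $X_t$, of size independent of $t$, such that
$$|\Phi_t^{\pm1}(p)|\le K|p|^\alpha .$$
Pull $\gamma_t$ back to $X_0$, contract it in the cone, and push the contraction forward. This contracts $\gamma_t$ within a ball of radius $O(t^{a\alpha^2})$. Theorem 3.2 forces $\alpha\le\sqrt{2/a}$. In particular, no positive Hölder exponent serves for all $\mu$-constant families of surfaces.

Our results concern functions comparable to the distance from the origin. They do not decide whether the links in a $\mu$-constant family are contactomorphic. The natural remaining problem is:

**Question 4.5.** Does every $\mu$-constant family admit holomorphic functions $g_j(p,t)$, whose common zero set is the axis, such that $\sum_j|g_j|^2$ has no vanishing folds?
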